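\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\Clog}{\C_{p,\log}}
\newcommand{\Qbar}{\overline{\Q}_p}
\DeclareMathOperator{\td}{tr.deg.}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Zilber's conjectures for the $p$-adic logarithm}
\author{Claude}
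\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the field $\C_p$ with the Iwasawa logarithm is quasiminimal, which is the $p$-adic form of Zilber's conjecture on complex exponentiation. More precisely, every free rotund variety meets the graph of the logarithm, at points whose logarithms are linearly independent over any given finite set. Hence $\C_p$ satisfies the logarithmic versions of all of Zilber's axioms except possibly Schanuel's, and the $p$-adic form of Zilber's strong conjecture is equivalent to the $p$-adic Schanuel conjecture.

The solutions are constructed from convergent series, after splitting the variety into independent layers in a way that preserves rotundity. We also deduce that the logarithm commutes with some discontinuous automorphisms of $\C_p$, and with some isomorphism between $\C_p$ and $\Qbar$.
\end{abstract}

\maketitle
\tableofcontents

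\section{Introduction}

Zilber \cite{Zil05} isolated a list of axioms for exponential fields that has exactly one model in each uncountable cardinality; a complete proof is in \cite{BK18}. These models are \emph{quasiminimal}: if a subset of the field is invariant under the automorphisms fixing some countable set, and in particular if it is definable, then it is countable or cocountable. He conjectured that $\C_{\exp}$ is quasiminimal and, more strongly, that it is the model of cardinality $2^{\aleph_0}$.

The strong conjecture has two halves. One is Schanuel's conjecture. The other says that the systems of equations described by \emph{free rotund} varieties have solutions in general position. Bays and Kirby \cite{BK18} showed that the bare existence of solutions implies quasiminimality. Solutions have been found for several classes of varieties \cite{BM17,AKM23,Gal23,MM24}, and complex powers are known to be quasiminimal \cite{GK23}, but both conjectures are open. Quasiminimality can fail for other entire functions \cite{Dem26}.

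The same questions can be asked over $\C_p$. There the exponential converges only on a disc, and naming a disc destroys quasiminimality. Its inverse, however, is global. The Iwasawa logarithm is the unique homomorphism
\[
\log:\C_p^\times\to\C_p
\]
with $\log p=0$ and $\log(1+x)=\sum_{k\geq1}(-1)^{k-1}x^k/k$ for $|x|<1$. It is surjective, with countable kernel. We write $\Clog$ for the structure $(\C_p,+,\cdot,\log)$.

The closest earlier work is by Eterovi\'c and Vermeulen \cite{EV26}. They study transcendence questions for the $p$-adic exponential, and they obtain quasiminimality for the Tate uniformisation blurred by a dense set, following Kirby's treatment of blurred complex exponentiation \cite{Kir19}. Those arguments find solutions because the blurred graph is dense. The graph of $\log$ is closed and nowhere dense, and as far as we know the $p$-adic forms of Zilber's conjectures have remained open. We prove the first one.

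\begin{thm}\label{thm:qm}
The structure $\Clog$ is quasiminimal. In particular, neither the valuation ring nor $\Q_p$ is definable in it.
\end{thm}

This follows from a solvability theorem, which has no restriction on the shape of the variety. The terminology is recalled in Section \ref{sec:def}.

\begin{thm}\label{thm:sc}
Let $V\subset\C_p^n\times(\C_p^\times)^n$ be a free rotund variety of dimension $n$, and let $S\subset\C_p$ be finite. The points $(\log w,w)\in V$ such that $\log w_1,\dots,\log w_n$ are $\Q$-linearly independent over the span of $S$ are Zariski dense in $V$.
\end{thm}

The linear independence is exactly what the strong conjecture requires. Over $\C$, the known general deduction of it from bare solvability assumes the conjectures of both Schanuel and Zilber--Pink \cite{KZ14}; see also \cite{Bay26}. Here it is unconditional, so only the transcendence half is left.

\begin{thm}\label{thm:cat}
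The structure $\Clog$ is isomorphic to the unique pseudo-logarithmic field of cardinality $2^{\aleph_0}$ if and only if the $p$-adic Schanuel conjecture holds.
\end{thm}

Our argument has a parallel in Mantova's construction of involutions on Zilber fields \cite{Man11}. He separates modulus from phase by passing from a variety to its product with an independent conjugate, proves that rotundity survives, and then prescribes the exponential on each part separately. We separate modulus from phase with respect to an auxiliary valuation. To find that valuation, we cut a generic point of $V$ into layers, conjugate the layers independently, and prove that rotundity survives (Theorem \ref{thm:rotund}). Our proof of this is different from his: it is a minimisation, in the spirit of the duality for weighted matchings used to analyse polynomial matrices \cite{Mur00}. We also use degenerations to cosets of tori, as Gallinaro does for exponential sums \cite{Gal23}.

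The last step of the proof is specific to the $p$-adic absolute value, and we make no claim about $\C_{\exp}$.

\subsection*{Structure of the paper}
Section \ref{sec:def} lists the definitions and the axioms. Section \ref{sec:cons} introduces formal solutions and states their existence. Section \ref{sec:facts} collects consequences of theorems of Ax and Deligne, and Section \ref{sec:ccp} proves the countable closure property. Sections \ref{sec:split} and \ref{sec:phase} contain the geometric part of the argument. The three theorems are proved in Section \ref{sec:proof}, and Section \ref{sec:further} gives some complements.

\section{Definitions and axioms}\label{sec:def}

All fields have characteristic $0$, and a bar denotes algebraic closure. We fix a prime $p$, write $K=\C_p$ with $|p|=1/p$, and let $\mf=\{x\in K:|x|<1\}$. We put $\G=\G_a\times\G_m$, and write points of $\G^n$ as $(z,w)$ with $z\in\G_a^n$ and $w\in\G_m^n$.

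\subsection{Definitions}

\begin{notation}
For $\ell\in\Z^n$, let $\ell\cdot z=\sum\ell_iz_i$ and $w^\ell=\prod w_i^{\ell_i}$. For a subspace $L\subset\Q^n$, let
\[
z_L=\{\ell\cdot z:\ell\in L\cap\Z^n\},\qquad w_L=\{w^\ell:\ell\in L\cap\Z^n\}.
\]
Logarithms, derivations and quotients are applied to tuples coordinatewise.
\end{notation}

\begin{defn}
Let $V\subset\G^n$ be a closed irreducible subvariety over an algebraically closed field $k$, with generic point $(z,w)$. It is \emph{rotund} if
\[
\td(z_L,w_L/k)\geq\dim L\quad\text{for all subspaces }L\subset\Q^n.
\]
It is \emph{additively free} if $\ell\cdot z\notin k$ for all non-zero $\ell\in\Z^n$, \emph{multiplicatively free} if $w^\ell\notin k$ for all such $\ell$, and \emph{free} if it is both.
\end{defn}

\begin{defn}
A \emph{logarithmic field} is an algebraically closed field $k$ with a surjective homomorphism $\log:k^\times\to k$. Its \emph{graph} is $\Gamma=\{(\log w,w):w\in k^\times\}$, and a \emph{solution} of $V\subset\G^n$ is a point of $V\cap\Gamma^n$.

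An algebraically closed subfield $A\subset k$ is \emph{closed} if $\td(z,w/A)>m$ whenever $m\geq1$ and the $m$ components of $(z,w)\in\Gamma^m$ are linearly independent modulo $\Gamma\cap\G(A)$.
\end{defn}

The group $\Gamma$ is divisible and projects onto both factors. Thus a logarithmic field is a full $\Gamma$-field in the sense of \cite{BK18,Kir19}, and its closed subfields are the relatively $\Gamma$-closed ones.

\subsection{The axioms}
We group Zilber's axioms, written for a logarithm, according to their status in $\Clog$.

\subsubsection{Classical properties}
\begin{enumerate}
\item[(LOG)] $k$ is a logarithmic field.
\item[(KER)] $\log w=0$ if and only if $w^N\in p^{\Z}$ for some integer $N\geq1$.
\end{enumerate}

\subsubsection{A conjectural property}
\begin{enumerate}
\item[(SP)] If $\log w_1,\dots,\log w_n$ are $\Q$-linearly independent, then
\[
\td(\log w,w/\Q)\geq n.
\]
\end{enumerate}
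The $p$-adic Schanuel conjecture says that $\td(z,\exp z/\Q)\geq n$ for $\Q$-linearly independent $z_1,\dots,z_n$ in the disc of convergence of $\exp$. It is equivalent to (SP) for $\Clog$. Indeed, if $N$ is a large power of $p$, then $\exp(N\log w)$ is defined, and by (KER) it differs from $w^N$ by algebraic factors.

\subsubsection{Properties proved below}
\begin{enumerate}
\item[(SC)] \emph{Strong closedness}: for every free rotund $V\subset\G^n$ of dimension $n$ and every finite $S\subset k$, there is a solution $(z,w)$ of $V$ with $z_1,\dots,z_n$ linearly independent over the $\Q$-span of $S$.
\item[(CCP)] \emph{Countable closure property}: every finite subset of $k$ lies in a countable closed subfield.
\end{enumerate}

A model of the five axioms is a \emph{pseudo-logarithmic field}. The following results of Bays and Kirby are all the model theory we need.

\begin{fact}\label{fact:bk}
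\leavevmode
\begin{enumerate}
\item Let $k$ be an uncountable logarithmic field satisfying (CCP), in which every free rotund $V\subset\G^n$ of dimension $n$ has a solution. Then $k$ is quasiminimal, and it is isomorphic to each of its closed subfields of cardinality $|k|$.
\item Up to isomorphism, there is exactly one pseudo-logarithmic field of each uncountable cardinality.
\end{enumerate}
\end{fact}

For (1), see \cite[Theorem 11.6, Corollary 11.7]{BK18} and \cite[Fact 4.7]{Kir19}: once the smallest closed subfield is named, $k$ belongs to a quasiminimal class, whose members are determined by their dimension. Part (2) is \cite[Theorems 1.7 and 8.2]{BK18}, for the base $\Gamma$-field generated by the point $(0,p)$.

\section{The construction}\label{sec:cons}

We shall first solve some of the $n$ equations $z=\log w$ identically, in series depending on $r$ parameters. The remaining $r$ equations will then be solved by choosing the parameters.

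\subsection{Convergent series}
Fields of the following kind are standard; compare \cite{McD95}. Order $\Q^r$ by the sign of the last non-zero coordinate. For $q\leq r$ we identify $\Q^q$ with the convex subgroup spanned by $e_1,\dots,e_q$. Consider the Hahn field $K((s^{\Q^r}))$ and its valuation $v$. Note that $v$ is trivial on $K$.

A \emph{chart} is a tuple $t=(s^{\gamma_1},\dots,s^{\gamma_r})$, where $\gamma_1,\dots,\gamma_r$ are positive and form a basis of $\Q^r$. The ring $K\{t\}$ of power series that converge $p$-adically near the origin is a subring of the Hahn field. A chart $t'$ \emph{refines} $t$ if each $t_k$ is a monomial in $t'$ with non-negative integer exponents. In that case $K\{t\}\subset K\{t'\}$ is a local inclusion. Let
\[
\Pc_r=\bigcup_{t\text{ a chart}}K\{t\}[t_1^{-1},\dots,t_r^{-1}],
\]
so that $K=\Pc_0\subset\Pc_1\subset\cdots$.

\begin{lem}\label{lem:series}
Any finitely many non-zero elements of $\Pc_r$ can be written, in a common chart, as $t^\alpha\varepsilon$ with $\alpha\in\Z^r$ and $\varepsilon\in K\{t\}^\times$. Moreover, $\Pc_r$ is an algebraically closed field with value group $\Q^r$.
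\end{lem}

\begin{proof}
Take finitely many positive vectors with common denominator $D$. Put $\gamma_1=e_1/D$ and $\gamma_k=(e_k-Ne_{k-1})/D$ for $k>1$. The $k$-th coordinate of $\sum_jc_je_j/D$ in this basis is $\sum_{j\geq k}c_jN^{j-k}$. For our vectors this is a non-negative integer once the integer $N$ is large. So any finitely many $s^\gamma$ with $\gamma>0$ are monomials with non-negative exponents in one chart. In particular, any two charts have a common refinement.

Let $f\in K\{t\}$ be non-zero. By Dickson's lemma, its support has finitely many minimal elements $\alpha_1,\dots,\alpha_m$ for the componentwise order. Grouping terms gives $f=\sum t^{\alpha_i}f_i$ with $f_i\in K\{t\}^\times$. The values $v(t^{\alpha_i})$ are distinct; say the first is the least. In a refinement where the $t^{\alpha_i-\alpha_1}$ have non-negative exponents, $f/t^{\alpha_1}$ is a unit. This proves the first statement.

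It follows that $\Pc_r$ is a field, with valuation ring $\bigcup_tK\{t\}$. Each $K\{t\}$ is henselian by the implicit function theorem, so the union is henselian. The residue field is algebraically closed of characteristic $0$ and the value group is divisible. Hence $\Pc_r$ is algebraically closed.
\end{proof}

We think of $s^{v(f)}$ as the \emph{modulus} of $f\in\Pc_r^\times$, and of $f/s^{v(f)}$ as its \emph{phase}. Phases have logarithms in $\Pc_r$. If $v(f)=0$, write $f=c(1+g)$ with $c\in K^\times$, $g\in K\{t\}$ and $g(0)=0$, and put
\[
\Log f=\log c+\sum_{k\geq1}(-1)^{k-1}g^k/k\in K\{t\}.
\]
This defines a homomorphism independent of the chart, and $(\Log f)(\tau)=\log(f(\tau))$ for all sufficiently small $\tau\in K^r$.

For $1\leq k\leq r$, let $\partial_k$ be the derivation of $\Pc_r$ that multiplies each term $cs^\gamma$ by the $k$-th coordinate of $\gamma$. The common kernel of the $\partial_k$ is $K$, and $\partial_k\Log f=\partial_kf/f$.

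\subsection{Formal solutions}

\begin{defn}
A \emph{formal solution} of $V\subset\G^n$ is a point $(z,w)\in V(\Pc_r)$, for some $r$, which is generic over $K$ and satisfies the following conditions:
\begin{enumerate}
\item[(F1)] the values $v(w_1),\dots,v(w_n)$ span $\Q^r$;
\item[(F2)] $a\cdot z=\Log w^a$ for all $a\in\Z^n$ such that $v(w^a)=0$.
\end{enumerate}
\end{defn}

For example, the variety $w_1+w_2=1$, $z_1^2+z_2=0$ has the formal solution
\[
w=(t^2,1-t^2),\qquad z_2=\Log(1-t^2),\qquad z_1=\sqrt{-z_2}=t+t^3/4+\cdots.
\]
To get an actual solution we still need $2\log\tau=z_1(\tau)$. On a disc $c(1+\mf)$ with $c$ small, the right hand side is bounded and the left hand side is not. We shall see that this forces the two sides to meet.

The same happens in general, so most of the work lies in the next statement.

\begin{thm}\label{thm:formal}
Every multiplicatively free rotund variety $V\subset\G^n$ over $K$ of dimension $n$ has a formal solution.
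\end{thm}

The difficulty is a circularity. The valuation decides which equations appear in (F2), but imposing those equations can change the values of the other coordinates. We break the circle by arranging the coordinates in layers that can be treated one after the other.

\section{Some facts about derivations and corners}\label{sec:facts}

\subsection{Ax's theorem}

\begin{fact}[{\cite[Theorem 3]{Ax71}}]\label{fact:ax}
Let $\Delta$ be a set of derivations of a field $E$, with common kernel $C$. Let $(x,y)\in\G^m(E)$ satisfy $Dx=Dy/y$ for all $D\in\Delta$. If $x_1,\dots,x_m$ are $\Q$-linearly independent modulo $C$, then
\[
\td(x,y/C)\geq m+\rank(Dx_i)_{D,i}.
\]
\end{fact}

\begin{lem}\label{lem:der}
Let $E=C(x,y)$ with $(x,y)\in\G^m(E)$. Suppose that a non-zero $C$-derivation $D$, from $E$ to an extension field, satisfies $Dx=Dy/y$. Then there is a proper subspace $L\subset\Q^m$ such that
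\[
\td(x_L,y_L/C)-\dim L<\td(E/C)-m.
\]
\end{lem}

\begin{proof}
The conditions on $D$ are linear over $E$, so we may assume that $D$ takes values in $E$. The space $L=\{\ell:D(\ell\cdot x)=0\}$ is proper, and $\ker D$ contains $C(x_L,y_L)$. Apply Fact \ref{fact:ax} to the pairs $(\ell\cdot x,y^\ell)$, for $\ell$ in an integral basis of a complement of $L$. We get $\td(E/C(x_L,y_L))\geq m-\dim L+1$.
\end{proof}

\begin{lem}\label{lem:logs}
Let $y_1,\dots,y_m\in\Pc_r^\times$ be multiplicatively independent modulo $K^\times$, with values spanning $\Q^r$. Then $y$ and the elements $\Log y^a$, for $a\in\Z^m$ with $v(y^a)=0$, have transcendence degree at least $m$ over $K$.
\end{lem}

\begin{proof}
Adjoin indeterminates $\lambda_1,\dots,\lambda_r$ with $\partial_k\lambda_i=\delta_{ik}$, and put
\[
x_i=v(y_i)\cdot\lambda+\Log\bigl(y_i/s^{v(y_i)}\bigr).
\]
Then $\partial_kx=\partial_ky/y$. For $\ell\neq0$ we have $y^\ell\notin K$, so $\ell\cdot x$ is not killed by all the $\partial_k$. The matrix $(\partial_kx_i)$ has rank $r$, since its residue is the matrix of the $v(y_i)$. Fact \ref{fact:ax} gives $\td(x,y/K)\geq m+r$. Finally, the vectors $a$ with $v(y^a)=0$ form a group of rank $m-r$, and for them $a\cdot x=\Log y^a$.
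\end{proof}

\subsection{Corners}
Let $B$ be an algebraically closed field, let $y$ be an $m$-tuple of non-zero elements of an extension, and let $r=\td(y/B)$.

\begin{defn}
A \emph{corner} of $y$ over $B$ is a closed point on a smooth $B$-variety with function field $B(y)$, together with local parameters $u_1,\dots,u_r$, such that
\[
y_i=u_1^{M_{i1}}\cdots u_r^{M_{ir}}\cdot(\text{a unit at the point})
\]
for an integer matrix $M$ of rank $r$. We call $M$ the \emph{order matrix}, and its column span in $\Q^m$ the \emph{order space}.
\end{defn}

The next lemma says that an order space can replace the tangent space in a transversality condition. Statements of this kind occur in \cite{Gal23}. The link between corners and top weight cohomology is well known; see for instance \cite{Hac08}.

\begin{lem}\label{lem:corner}
Let $\Omega$ be an extension of $B(y)$, and let $T\subset\Omega^m$ be the space of the vectors $Dy/y$, where $D:B(y)\to\Omega$ is a $B$-derivation. If $T\oplus U=\Omega^m$, then some corner has an order space $N$ with $(N\otimes\Omega)\oplus U=\Omega^m$.
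\end{lem}

\begin{proof}
The case $r=0$ is trivial. Otherwise, an $r$-dimensional space is a complement of $U$ if and only if a fixed linear form does not vanish on its Pl\"ucker vector. So it suffices to show that the Pl\"ucker vector of $T$ is a linear combination of the vectors of minors $(\det M_J)_{|J|=r}$ of the corners. These vectors are rational. We therefore take rational numbers $c_J$ with $\sum_Jc_J\det M_J=0$ for every corner, and prove that
\[
\eta=\sum_{|J|=r}c_J\bigwedge_{i\in J}\frac{dy_i}{y_i}
\]
vanishes in $\Omega^r_{B(y)/B}$.

Choose a smooth projective model $X$ of $B(y)$, and a simple normal crossings divisor $Z$ such that the $y_i$ are units on $X^\circ=X\setminus Z$. By the Lefschetz principle we may work over $\C$. The form $\eta$ is closed and has logarithmic poles along $Z$. At a point where $r$ components of $Z$ meet, its iterated residue is $\sum_Jc_J\det M_J$, where $M$ records the orders of the $y_i$ along those components. This is zero: either the point is a corner, or all the minors vanish.

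We now use the mixed Hodge structure on $H^r(X^\circ)$ \cite{Del71}. Since the iterated residues vanish, the class of $\eta$ lies in $W_{2r-1}$, by the construction of the weight filtration. The class is also pulled back from $H^r(\G_m^m)$, which is pure of weight $2r$. Morphisms of mixed Hodge structures are strict \cite[2.3.5]{Del71}, so the class is zero. Global logarithmic forms inject into cohomology \cite[3.2.13, 3.2.14]{Del71}, so $\eta=0$.
\end{proof}

\section{The countable closure property}\label{sec:ccp}

Zilber's argument for $\C_{\exp}$ \cite[Lemma 5.12]{Zil05} adapts to $\Clog$ as follows.

\begin{lem}\label{lem:closed}
Let $A\subset K$ be an algebraically closed subfield. Suppose that for every variety $Z\subset\G^m$ defined over $A$, the isolated points of $Z\cap\Gamma^m$ have coordinates in $A$. Then $A$ is closed.
\end{lem}

\begin{proof}
Otherwise, take $(z,w)\in\Gamma^m$ linearly independent modulo $\Gamma\cap\G(A)$, with $\td(z,w/A)\leq m$ and with $m\geq1$ minimal. By minimality, $\td(z_L,w_L/A)\geq\dim L$ for every proper subspace $L$. By Lemma \ref{lem:der}, no non-zero $A$-derivation $A(z,w)\to K$ satisfies $Dz=Dw/w$.

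Let $Z$ be the locus of $(z,w)$ over $A$, and let $P_1,\dots,P_k$ generate its ideal. Tangent vectors to $Z$ at $(z,w)$ correspond to $A$-derivations $A(z,w)\to K$. Hence the locally analytic map $y\mapsto(P_i(\log y,y))_i$ has injective derivative at $w$. So $(z,w)$ is isolated in $Z\cap\Gamma^m$ and has coordinates in $A$, a contradiction.
\end{proof}

\begin{prop}\label{prop:ccp}
The structure $\Clog$ satisfies (CCP).
\end{prop}

\begin{proof}
The topology of $K$ is second countable, so every subset of $\G^m(K)$ has at most countably many isolated points. Starting from a finite set, alternately take the algebraic closure and adjoin the isolated solutions of all varieties defined so far. The union of the first $\omega$ stages is countable, and it is closed by Lemma \ref{lem:closed}.
\end{proof}

\section{Rotundity for splittings}\label{sec:split}

In this section and the next, $V\subset\G^n$ is a rotund variety over $K$ of dimension $n$, with function field $F=K(z,w)$.

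\subsection{The layers}
A \emph{flag} is a weakly increasing sequence $\Lambda=(\Lambda_j)_{j\in\Z}$ of subspaces of $\Q^n$, equal to $0$ for $j\ll0$ and to $\Q^n$ for $j\gg0$. Its \emph{cost} is
\[
\Phi(\Lambda)=\sum_{j\in\Z}\bigl(\td(w_{\Lambda_j},z_{\Lambda_{j-1}}/K)-\dim\Lambda_{j-1}\bigr).
\]
The terms are non-negative by rotundity, and they vanish for large $|j|$ because $\dim V=n$. We may thus fix a flag of least cost. Put
\[
F_j=K(w_{\Lambda_j},z_{\Lambda_{j-1}}).
\]

After shifting the indices, we have $\Lambda_0=0$ and $\Lambda_h=\Q^n$ for some $h$. Our hypotheses and the notion of formal solution are invariant under $\mathrm{GL}_n(\Z)$, so we may assume that each $\Lambda_j$ is spanned by an initial segment of the standard basis. The coordinates then fall into blocks $(z^{(j)},w^{(j)})$ of size $n_j=\dim\Lambda_j/\Lambda_{j-1}$, with $n_0=n_{h+1}=0$, and
\[
F_0=K,\qquad F_j=F_{j-1}(z^{(j-1)},w^{(j)}),\qquad F_{h+1}=F.
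\]

\subsection{The splitting}
Let $\Omega$ be a large algebraically closed extension of $K$. Choose $K$-embeddings $\sigma_1,\dots,\sigma_{h+1}:\overline F\to\Omega$ whose images are algebraically independent over $K$. Let $C$ be the algebraic closure of the compositum of the fields $\sigma_jF_{j-1}$.

\begin{defn}
The \emph{splitting} of $V$ is the locus $\check V\subset\G^n$ over $C$ of the point $(x,y)$ with blocks
\[
x^{(j)}=\sigma_{j+1}z^{(j)},\qquad y^{(j)}=\sigma_jw^{(j)}\qquad(1\leq j\leq h).
\]
\end{defn}

Thus the additive and the multiplicative part of each block are moved by different embeddings.

\begin{thm}\label{thm:rotund}
The splitting $\check V$ is rotund of dimension $n$.
\end{thm}

\begin{proof}
Let $E_0=C$ and $E_j=E_{j-1}(x^{(j-1)},y^{(j)})$. This is the compositum of $C$ with $\sigma_1F_1,\dots,\sigma_jF_j$. By independence of the embeddings, every subset $\Sigma\subset F_j$ satisfies
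\begin{equation}\label{eq:indep}
\td(\sigma_j\Sigma/E_{j-1})=\td(\Sigma/F_{j-1}).
\end{equation}
In particular $\dim\check V=\sum_j\td(F_j/F_{j-1})=n$.

Let $L\subset\Q^n$ be a subspace, and put $L_j=\Lambda_{j-1}+(L\cap\Lambda_j)$. Then $\Lambda_{j-1}\subset L_j\subset\Lambda_j$, so $(L_j)$ is a flag, and $\sum_j\dim L_j/\Lambda_{j-1}=\dim L$. The field $R_j=K(w_{L_j},z_{L_{j-1}})$ lies between $F_{j-1}$ and $F_j$. Subtract the $(j-1)$-th term of $\Phi(\Lambda)$ from the $j$-th term of $\Phi((L_j))$ and sum over $j$. Minimality gives
\begin{equation}\label{eq:min}
0\leq\Phi((L_j))-\Phi(\Lambda)=\sum_{j=1}^{h+1}\td(R_j/F_{j-1})-\dim L.
\end{equation}

Now let $\Sigma_j=y_{L\cap\Lambda_j}\cup x_{L\cap\Lambda_{j-1}}$, a subset of $E_j\cap C(x_L,y_L)$. For integral $\ell\in\Lambda_j$ we have $y^\ell/\sigma_j(w^\ell)\in E_{j-1}$, because the factors from block $j$ cancel. Likewise, for integral $\ell\in\Lambda_{j-1}$ we have $\ell\cdot x-\sigma_j(\ell\cdot z)\in E_{j-1}$. Since $R_j$ is algebraic over $F_{j-1}(w_{L\cap\Lambda_j},z_{L\cap\Lambda_{j-1}})$, equation \eqref{eq:indep} gives $\td(\Sigma_j/E_{j-1})=\td(R_j/F_{j-1})$. By \eqref{eq:min},
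\[
\td(x_L,y_L/C)\geq\sum_{j=1}^{h+1}\td(\Sigma_j/E_{j-1})\geq\dim L.\qedhere
\]
\end{proof}

\subsection{Tangent spaces}
For $1\leq j\leq h+1$, regard $\Omega$ as an extension of $\overline{F_j}$ through $\sigma_j$. Let $T_j\subset\Omega^{n_{j-1}}\oplus\Omega^{n_j}$ be the space of the vectors
\[
\bigl(Dz^{(j-1)},\,Dw^{(j)}/w^{(j)}\bigr),
\]
where $D:\overline{F_j}\to\Omega$ is a derivation vanishing on $F_{j-1}$. The vector determines $D$, so $\dim T_j=\td(F_j/F_{j-1})$.

\begin{defn}
Let $0\leq j\leq h$. A subspace $N\subset\Omega^{n_j}$ is \emph{admissible at $j$} if the following linear map is bijective:
\begin{align*}
\Psi_{j,N}:N\oplus T_{j+1}\oplus\dots\oplus T_{h+1}&\to\Omega^{n_j}\oplus\dots\oplus\Omega^{n_h},\\
\bigl(\beta_j,(\alpha_j,\beta_{j+1}),\dots,(\alpha_h,\beta_{h+1})\bigr)&\mapsto(\alpha_j-\beta_j,\dots,\alpha_h-\beta_h).
\end{align*}
\end{defn}

\begin{cor}\label{cor:adm}
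The zero space is admissible at $0$.
\end{cor}

\begin{proof}
The source and the target of $\Psi_{0,0}$ both have dimension $n$. An element of the kernel is given by derivations $D_1,\dots,D_{h+1}$. By \eqref{eq:indep}, the images under the $\sigma_j$ of transcendence bases of the $F_j/F_{j-1}$ together form a transcendence basis of $C(x,y)/C$. So there is a $C$-derivation $D:C(x,y)\to\Omega$ with $D\circ\sigma_j=D_j$ on $F_j$ for all $j$. Being in the kernel means that $Dx=Dy/y$. By Theorem \ref{thm:rotund} and Lemma \ref{lem:der}, $D=0$.
\end{proof}

\section{Moduli and phases}\label{sec:phase}

We now choose a corner in each layer. Its order space will provide the moduli, and the orthogonal space will provide the phases.

\subsection{Choosing the corners}

\begin{prop}\label{prop:tower}
There are subspaces $N_j\subset\Q^{n_j}$ and algebraically closed fields
\[
K=B_0\subset\overline{F_1}\subset B_1\subset\dots\subset\overline{F_h}\subset B_h=\overline F
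\]
with the following properties for $1\leq j\leq h$.
\begin{enumerate}
\item The field $\overline{F_j}$ is algebraic over $B_{j-1}(w^{(j)})$, and $N_j$ is the order space of a corner of $w^{(j)}$ over $B_{j-1}$.
\item As $a$ runs through a basis of $N_j^\perp$, the elements $a\cdot z^{(j)}$ form a transcendence basis of $B_j$ over $\overline{F_j}$.
\end{enumerate}
\end{prop}

\begin{proof}
We identify rational subspaces with their spans over $\Omega$. We choose $N_j$ admissible at $j$ by induction, starting from $N_0=0$ by Corollary \ref{cor:adm}.

Suppose that $N_j$ has been chosen, where $0\leq j\leq h$. Let $B_j$ be the algebraic closure of the field generated over $F_j$ by the $a\cdot z^{(j)}$ with $a\in N_j^\perp$. Since $\Psi_{j,N_j}$ is surjective, so is the map
\[
T_{j+1}\to\Omega^{n_j}/N_j,\qquad(\alpha,\beta)\mapsto\alpha.
\]
Thus, for $a$ in a basis of $N_j^\perp$, derivations over $F_j$ can take arbitrary values on the elements $a\cdot z^{(j)}$. This proves (2).

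The kernel $T'$ of this map corresponds to the derivations of $\overline{F_{j+1}}$ that vanish on $B_j$. If $(\alpha,0)\in T'$, then $(\alpha,(\alpha,0),0,\dots,0)$ is in the kernel of $\Psi_{j,N_j}$, so $\alpha=0$. Hence no non-zero derivation of $\overline{F_{j+1}}$ vanishes on $B_j(w^{(j+1)})$, and $\overline{F_{j+1}}$ is algebraic over that field. For $j=h$ this says that $B_h=\overline F$, and we stop.

If $j<h$, let $T\subset\Omega^{n_{j+1}}$ be the projection of $T'$. It is the tangent space of Lemma \ref{lem:corner} for $w^{(j+1)}$ over $B_j$, and
\[
\dim T=\dim T'=\dim T_{j+1}-n_j+\dim N_j.
\]
Every element of the kernel of $\Psi_{j+1,T}$ lifts to the kernel of $\Psi_{j,N_j}$. So $\Psi_{j+1,T}$ is injective, and by counting dimensions it is bijective.

Let $I$ be the image of $T_{j+2}\oplus\dots\oplus T_{h+1}$ under $\Psi_{j+1,T}$. This sum maps isomorphically onto $I$, and $I$ together with the first summand $\Omega^{n_{j+1}}$ spans the target. Therefore a subspace of $\Omega^{n_{j+1}}$ is admissible at $j+1$ exactly when it is a complement of $U=I\cap\Omega^{n_{j+1}}$. Since $T$ is such a complement, Lemma \ref{lem:corner} gives a corner whose order space $N_{j+1}$ is admissible at $j+1$.
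\end{proof}

\subsection{Expanding at the corners}

\begin{lem}\label{lem:expand}
Let $B$ be algebraically closed and let $\iota:B\to\Pc_q$ be an embedding. Suppose that $y$ has a corner over $B$ with order matrix $M$ of rank $r$. Then $\iota$ extends to an embedding $\overline{B(y)}\to\Pc_{q+r}$ such that the last $r$ coordinates of $v(\iota y_i)$ are $M_{i1},\dots,M_{ir}$.
\end{lem}

\begin{proof}
Let $\mathcal O\subset\Pc_{q+r}$ be the valuation ring of the coarsening of $v$ with values in $\Q^{q+r}/\Q^q$. It contains $\Pc_q$, and it is henselian because $\Pc_{q+r}$ is algebraically closed. Sending the local parameters $u_k$ to $s^{e_{q+k}}$ extends $\iota$ to a local homomorphism $B[u]_{(u)}\to\mathcal O$.

The local ring of the corner is a localisation of an \'etale algebra over $B[u]_{(u)}$, with the same residue field. So the homomorphism extends to this local ring. The extension is injective, since the $s^{e_{q+k}}$ are algebraically independent over $\Pc_q$. It sends units to elements with value in $\Q^q$. Finally, we extend it to the algebraic closure of the fraction field.
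\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
Put $r_j=\dim N_j$, $q_j=r_1+\dots+r_j$ and $m_j=n_1+\dots+n_j$. By Proposition \ref{prop:tower},
\[
\td(B_j/K)=m_j,\qquad\td(F_j/K)=m_{j-1}+r_j.
\]
We regard $\Z^{m_j}$ as the set of integral points of $\Lambda_j$. By induction on $j$, we construct a $K$-embedding $\iota:B_j\to\Pc_{q_j}$ such that:
\begin{enumerate}
\item[(a)] the values $v(\iota w^\ell)$, for $\ell\in\Z^{m_j}$, span $\Q^{q_j}$;
\item[(b)] for every $a$ in $A_j=\{a\in\Z^{m_j}:v(\iota w^a)=0\}$, we have $a\cdot z\in B_j$ and $\iota(a\cdot z)=\Log\iota w^a$.
\end{enumerate}
The case $j=0$ is trivial, and for $j=h$ the point $(\iota z,\iota w)$ is a formal solution.

Suppose that $\iota$ is defined on $B_{j-1}$. Extend it to $\overline{F_j}$ by Lemma \ref{lem:expand}, using the corner with order space $N_j$ and order matrix $M$. For $\ell\in\Z^{m_j}$ with last block $\ell^{(j)}$, the value $v(\iota w^\ell)$ is equal to $\ell^{(j)}M$ modulo $\Q^{q_{j-1}}$. Together with the inductive hypothesis, this proves (a). It also gives an exact sequence
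\[
0\to A_{j-1}\otimes\Q\to A_j\otimes\Q\to N_j^\perp\to0,
\]
where the second map takes the last block.

Let $k=n_j-r_j$, and choose $a_1,\dots,a_k\in A_j$ mapping to a basis of $N_j^\perp$. The blocks $z^{(1)},\dots,z^{(j-1)}$ lie in $F_j$. So by Proposition \ref{prop:tower}(2), the elements $a_i\cdot z$ form a transcendence basis of $B_j$ over $\overline{F_j}$.

Consider the field generated over $\iota\overline{F_j}$ by the $k$ elements $\Log\iota w^{a_i}$. It contains $\iota w_1,\dots,\iota w_{m_j}$. By (b) for $j-1$, it also contains $\Log\iota w^a$ for all $a\in A_j$. Since $V$ is multiplicatively free, Lemma \ref{lem:logs} shows that its transcendence degree over $K$ is at least $m_j$. As $\td(F_j/K)=m_j-k$, the $k$ logarithms are algebraically independent over $\iota\overline{F_j}$.

We can therefore set $\iota(a_i\cdot z)=\Log\iota w^{a_i}$, and extend $\iota$ to $B_j$ because $\Pc_{q_j}$ is algebraically closed. Property (b) now holds on a subgroup of finite index in $A_j$. Both sides are additive in $a$, so it holds on all of $A_j$.
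\end{proof}

\section{\texorpdfstring{$\Clog$}{The p-adic logarithm} is strongly closed}\label{sec:proof}

It remains to turn formal solutions into actual ones. We need a Rouch\'e principle: bounded perturbations cannot remove all the zeros of the logarithm.

\begin{lem}\label{lem:rouche}
Let $f_1,\dots,f_r\in K[[x_1,\dots,x_r]]$ have bounded coefficients. Then there is $\xi\in\mf^r$ such that $\log(1+\xi_k)=f_k(\xi)$ for all $k$.
\end{lem}

\begin{proof}
For $0<\rho<1$, the maximum of $\rho^d/|d|$ over the integers $d\geq1$ is attained at a power of $p$. It is attained only once, unless $\rho=p^{-1/(p^i(p-1))}$ for some $i\geq0$, and it tends to infinity as $\rho\to1$. Choose $\pi\in\mf$ such that for $\rho=|\pi|$ the maximum is attained at a single $d$ and exceeds a bound for all the coefficients of the $f_k$.

In the Tate algebra $K\langle X_1,\dots,X_r\rangle$, with the Gauss norm, we then have
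\[
\varphi_k:=\frac{\log(1+\pi X_k)-f_k(\pi X)}{(-1)^{d-1}\pi^d/d}=X_k^d+\psi_k,\qquad\|\psi_k\|<1.
\]
Consider the linear map
\[
\Theta:K\langle Y_1,\dots,Y_r\rangle^{d^r}\to K\langle X\rangle,\qquad(g_\alpha)\mapsto\sum_{\alpha\in\{0,\dots,d-1\}^r}X^\alpha g_\alpha(\varphi_1,\dots,\varphi_r).
\]
The corresponding map with $X_k^d$ in place of $\varphi_k$ is a bijective isometry. It differs from $\Theta$ by an operator of norm at most $\max_k\|\psi_k\|<1$, so $\Theta$ is bijective too.

Thus $K\langle X\rangle$ is a non-zero free module over $K\langle Y\rangle$ through $Y\mapsto\varphi$, and the ideal $(\varphi_1,\dots,\varphi_r)$ is proper. By the Nullstellensatz for Tate algebras \cite[\S7.1]{BGR84}, the $\varphi_k$ have a common zero in the closed unit polydisc. Multiplying it by $\pi$ gives $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sc}]
Fix a non-zero regular function $P$ on $V$. We must find a solution with the required independence at which $P$ does not vanish. Let $(z,w)\in V(\Pc_r)$ be a formal solution, given by Theorem \ref{thm:formal}. Since it is generic, $P(z,w)\neq0$.

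\emph{Choosing a chart.} By Gaussian elimination, the $K$-span of $1,z_1,\dots,z_n$ has a basis $f_0=1,f_1,\dots,f_m$ whose elements have distinct values under $v$. Write $z_j=\sum_ic_{ji}f_i$ with $c_{ji}\in K$. By Lemma \ref{lem:series} there is a chart $t$ in which $P(z,w)$ is a monomial times a unit, and
\[
w_j=t^{M_j}\varepsilon_j,\qquad f_i=t^{\alpha_i}\theta_i,\qquad\varepsilon_j,\theta_i\in K\{t\}^\times.
\]
The vectors $\alpha_i\in\Z^r$ are distinct.

By (F1), the matrix $M$ with rows $M_j$ has rank $r$. If $a\in\Z^n$ and $aM=0$, then $w^a=\varepsilon^a$, and (F2) gives $a\cdot(z-\Log\varepsilon)=0$. Hence
\[
z-\Log\varepsilon=Mg
\]
for some $r$-tuple $g$ in $K\{t\}[t_1^{-1},\dots,t_r^{-1}]$.

Choose $\delta>0$ so small that all these series converge at every $\tau\in(K^\times)^r$ with $\max_k|\tau_k|\leq\delta$. Shrinking $\delta$, we may also assume that at such $\tau$ we have $P(z(\tau),w(\tau))\neq0$, $|\theta_i(\tau)|=|\theta_i(0)|$ and $\log(\varepsilon(\tau))=(\Log\varepsilon)(\tau)$. Then $(z(\tau),w(\tau))\in V$, and
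\begin{equation}\label{eq:reduce}
z(\tau)-\log w(\tau)=M\bigl(g(\tau)-\log\tau\bigr).
\end{equation}

\emph{Solutions with prescribed absolute values.} Take any $b\in(K^\times)^r$ with $\max_k|b_k|\leq\delta$. Substitute $t_k=b_k(1+x_k)$ in $g$. For all $\alpha\in\Z^r$ the series $(1+x)^\alpha$ has integer coefficients, so the components of $g(b(1+x))-\log b$ are power series with bounded coefficients. By Lemma \ref{lem:rouche}, there is $\tau$ with $|\tau_k|=|b_k|$ and $\log\tau=g(\tau)$. By \eqref{eq:reduce}, the point $(z(\tau),w(\tau))$ is a solution of $V$, and $P$ does not vanish there.

\emph{Linear independence.} Let $H\subset K$ be the $\Q_p$-span of $S$ and the $c_{ji}$. Elements whose absolute values are distinct modulo $p^\Z$ are $\Q_p$-linearly independent. Since $H$ has finite dimension and $|K^\times|=p^\Q$, there is an integer $D\geq1$ such that $p^{\Z/D}$ contains the absolute values of all non-zero elements of $H$, and those of the $\theta_i(0)$.

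Choose distinct primes $l_1,\dots,l_r$, larger than $D$ and than every coordinate of every difference $\alpha_i-\alpha_{i'}$. Apply the previous step with $|b_k|=p^{-N-1/l_k}$ for a large integer $N$. For $i\neq i'$ we have
\[
\sum_k(\alpha_{ik}-\alpha_{i'k})/l_k\notin\tfrac1D\Z,
\]
so the numbers $|f_i(\tau)|$ are distinct modulo $p^{\Z/D}$. It follows that the non-zero terms of a sum $\sum_ih_if_i(\tau)$ with $h_i\in H$ have distinct absolute values. Such a sum therefore vanishes only when all the $h_i$ do.

Suppose now that $\ell\cdot z(\tau)$ lies in the $\Q$-span of $S$, with $\ell\in\Z^n$. Since $f_0=1$, this is a relation of the above form. It gives $\sum_j\ell_jc_{ji}=0$ for all $i\geq1$, that is, $\ell\cdot z\in K$. As $V$ is additively free, $\ell=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:qm} and \ref{thm:cat}]
The structure $\Clog$ has cardinality $2^{\aleph_0}$ and satisfies (LOG) and (KER). It satisfies (SC) by Theorem \ref{thm:sc} and (CCP) by Proposition \ref{prop:ccp}. By Fact \ref{fact:bk}(1) it is quasiminimal. The valuation ring and $\Q_p$ are neither countable nor cocountable, so they are not definable.

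The only remaining axiom is (SP), which is equivalent to the $p$-adic Schanuel conjecture. Theorem \ref{thm:cat} follows from Fact \ref{fact:bk}(2).
\end{proof}

\begin{rem}
Additive freeness was used only for the linear independence. Multiplicative freeness is needed even for the existence of solutions: the surface $w_1=1$, $z_1z_2=1$ in $\G^2$ is rotund and has none.
\end{rem}

\section{Further results}\label{sec:further}

\subsection{Other branches}
The proofs of Theorems \ref{thm:qm} and \ref{thm:sc} never use the value of $\log p$. They hold for every homomorphism $\C_p^\times\to\C_p$ that is given by the usual series on $1+\mf$.

\subsection{Automorphisms}
It is not known whether $\C_{\exp}$ has any automorphism besides the identity and complex conjugation. The $p$-adic version of this question now has an answer.

\begin{cor}
For every countable $A\subset\C_p$ there is a discontinuous automorphism of $\Clog$ fixing $A$ pointwise.
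\end{cor}

\begin{proof}
Continuous automorphisms preserve $\mf=\{x:x^k\to0\}$. This set is neither countable nor cocountable, so by Theorem \ref{thm:qm} it is not invariant under all the automorphisms fixing $A$.
\end{proof}

The group $\Gal(\Qbar/\Q_p)$ acts continuously on $\C_p$ by isometries that commute with $\log$. By the Ax--Sen--Tate theorem \cite{Ax70}, the fixed field of an open subgroup is the corresponding finite extension of $\Q_p$. So if the $p$-adic Schanuel conjecture holds, this group acts faithfully on the pseudo-logarithmic field of cardinality $2^{\aleph_0}$, with fixed field $\Q_p$. This is a conditional counterpart of the involution with real fixed field constructed in \cite{Man11}.

The same action also shows, unconditionally, that the logarithm cannot distinguish $\Qbar$ from its completion.

\begin{thm}
There is a field isomorphism $\Qbar\to\C_p$ that commutes with $\log$.
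\end{thm}

\begin{proof}
Let $Z\subset\G^m$ be defined over a finite extension $k$ of $\Q_p$. The isolated points of $Z\cap\Gamma^m$ form a countable set, which is permuted by $\Gal(\Qbar/k)$. The stabiliser of such a point is a closed subgroup of countable index in a compact group, so it is open by Baire's theorem. Hence the point has coordinates in $\Qbar$.

By Lemma \ref{lem:closed}, $\Qbar$ is a closed subfield of $\Clog$. It has cardinality $2^{\aleph_0}$, and Fact \ref{fact:bk}(1) applies.
\end{proof}

\begin{thebibliography}{AKM23}

\bibitem[AKM23]{AKM23} V. Aslanyan, J. Kirby and V. Mantova, \emph{A geometric approach to some systems of exponential equations}, Int. Math. Res. Not. (2023); arXiv:2105.12679.

\bibitem[Ax70]{Ax70} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra \textbf{15} (1970), 417--428.

\bibitem[Ax71]{Ax71} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. \textbf{93} (1971), 252--268.

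\bibitem[Bay26]{Bay26} M. Bays, \emph{SEAC from EAC modulo Schanuel: reduction to algebraic exponentials}, arXiv:2610.27963.

\bibitem[BK18]{BK18} M. Bays and J. Kirby, \emph{Pseudo-exponential maps, variants, and quasiminimality}, Algebra Number Theory \textbf{12} (2018), 493--549.

\bibitem[BGR84]{BGR84} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[BM17]{BM17} W. D. Brownawell and D. W. Masser, \emph{Zero estimates with moving targets}, J. Lond. Math. Soc. \textbf{95} (2017), 441--454.

\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[Dem26]{Dem26} S. Dembner, \emph{An entire function that violates quasiminimality}, arXiv:2610.08071.

\bibitem[EV26]{EV26} S. Eterovi\'c and F. Vermeulen, \emph{Hensel minimality, $p$-adic exponentiation and Tate uniformization}, arXiv:2602.16433.

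\bibitem[Gal23]{Gal23} F. Gallinaro, \emph{Exponential sums equations and tropical geometry}, Selecta Math. \textbf{29} (2023); arXiv:2203.13767.

\bibitem[GK23]{GK23} F. Gallinaro and J. Kirby, \emph{Quasiminimality of complex powers}, arXiv:2304.06450.

\bibitem[Hac08]{Hac08} P. Hacking, \emph{The homology of tropical varieties}, Collect. Math. \textbf{59} (2008), 263--273.

\bibitem[Kir19]{Kir19} J. Kirby, \emph{Blurred complex exponentiation}, Selecta Math. \textbf{25} (2019); arXiv:1705.04574.

\bibitem[KZ14]{KZ14} J. Kirby and B. Zilber, \emph{Exponentially closed fields and the conjecture on intersections with tori}, Ann. Pure Appl. Logic \textbf{165} (2014), 1680--1706.

\bibitem[Man11]{Man11} V. Mantova, \emph{Involutions on Zilber fields}, arXiv preprint, 2011, revised 2013.

\bibitem[MM24]{MM24} V. Mantova and D. Masser, \emph{Polynomial-exponential equations---some new cases of solvability}, Proc. Lond. Math. Soc. \textbf{129} (2024).

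\bibitem[McD95]{McD95} J. McDonald, \emph{Fiber polytopes and fractional power series}, J. Pure Appl. Algebra \textbf{104} (1995), 213--233.

\bibitem[Mur00]{Mur00} K. Murota, \emph{Matrices and matroids for systems analysis}, Springer, 2000.

\bibitem[Zil05]{Zil05} B. Zilber, \emph{Pseudo-exponentiation on algebraically closed fields of characteristic zero}, Ann. Pure Appl. Logic \textbf{132} (2005), 67--95.

\end{thebibliography}

\end{document}
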